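\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem*{theorem*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\ai}{\sqrt{-1}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom}
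\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title[Nahm transform and Bridgeland stability]{Nahm transform of complexes and\\ Bridgeland stability as slope stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Bridgeland stability on a smooth projective variety of any dimension, for the large volume stability conditions constructed by Li, is equivalent to slope stability of vector bundles on a flat torus. The equivalence is given by a sequence of Nahm transforms, and it respects Harder--Narasimhan filtrations and polystability. In particular, a complex is Bridgeland polystable if and only if its transforms admit Hermitian--Einstein metrics.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

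\subsubsection*{Overview}
A holomorphic vector bundle on a compact K\"ahler manifold carries a Hermitian--Einstein metric exactly when it is slope polystable \cite{Kob,Don,UY}. Hashimoto and Keller \cite{HK} explained why slopes enter: along a ray of Fubini--Study metrics, Donaldson's functional grows at a rate given by the slopes of a filtration of the bundle. A stability condition in the sense of Bridgeland \cite{Br} attaches weights of the same kind to filtrations of \emph{complexes}. It has been expected since the work of Douglas \cite{Dou} that these weights also govern the solvability of an equation. Now that Li \cite{Li} has constructed stability conditions on every smooth projective variety, the question can be asked in all dimensions.

We answer it for Li's stability conditions by showing that they can be converted into slope stability. The equation is then the Hermitian--Einstein equation itself.

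\medskip
Fix an elliptic curve $C$ without complex multiplication and an integer $N\ge2$. Let $T=C^N$, let $H_j\subset T$ be the kernel of the $j$-th projection, and let $\Phi$ be the Fourier--Mukai transform of $T$, which is the holomorphic form of the Nahm transform. We construct finite morphisms $f_k:T\to\PP^N$ and integers $n_k$, depending only on $T$. For a smooth projective variety $\iota:X\hookrightarrow\PP^N$ and integers $s_1<\dots<s_N$ we set
\[
\cN_k(E):=\Phi\Big([n_k]_*f_k^*\iota_*E\otimes\cO_T\big(-\textstyle\sum_j s_jH_j\big)\Big),\qquad E\in D^b(X),
\]
where $[n_k]$ is multiplication by $n_k$. The following is a short form of Theorems \ref{thmss} and \ref{thmhe}.

\begin{theorem*}
Let $\sigma$ be a large volume stability condition on $X$ (Definition \ref{deflv}), and let $\phi$ be a phase, which up to a shift we take in $[\frac12,\frac32]$. There are integers $s_1<\dots<s_N$, a flat K\"ahler metric $\omega$ on $T$ and a real number $\mu_\phi$ such that, for every nonzero $E\in D^b(X)$ and all large enough $k$:
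\begin{enumerate}
\item[(A)] $E$ is $\sigma$-semistable of phase $\phi$ if and only if $\cN_k(E)$ is a slope semistable vector bundle of slope $\mu_\phi$ on $(T,\omega)$;
\item[(B)] $E$ is $\sigma$-polystable of phase $\phi$ if and only if $\cN_k(E)$ is a vector bundle of slope $\mu_\phi$ which admits a Hermitian--Einstein metric with respect to $\omega$.
\end{enumerate}
\end{theorem*}

The stability condition is fixed here. Its volume is finite and does not depend on $E$, and it may be irrational or lie on a wall. The metric $\omega$ is given by an explicit formula in the central charge. The functors do not change when $\sigma$ moves in an open set, so Bridgeland wall-crossing becomes variation of a K\"ahler class. We also show that the transforms recover the Harder--Narasimhan filtration, and that the non-Archimedean Donaldson functional of \cite{HK} becomes the Bridgeland weight of a filtration (Corollary \ref{cordon}).

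The equation in (B) lives on the auxiliary torus. It is not a local equation on $X$, and we prove nothing about the deformed Hermitian Yang--Mills equation. The bound on $k$ in (A) depends on $E$ only through its mass, whereas in (B) it may depend on $E$ itself.

\medskip
The main idea is arithmetic. The map $f_k$ factors through an abelian variety $A_k$ isogenous to $T$. We choose $A_k$ so that its algebraic classes of bounded size are indistinguishable from polynomials in the polarisation. Objects of bounded mass on $A_k$ then behave as they would on a very general abelian variety, and yet all the Fourier--Mukai transforms of $T$ can be applied to them. For such objects we can move the stability condition a long way without meeting a wall. This gives vanishing theorems which force $\cN_k(E)$ to be a vector bundle. A second integrality property of $A_k$ bounds the destabilising subsheaves of this bundle, although its rank tends to infinity.

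\subsubsection*{Comparison to other works}
The closest precedent is for K3 and abelian surfaces. There Minamide--Yanagida--Yoshioka \cite{MYY} and Bayer--Macr\`i \cite{BM} used Fourier--Mukai partners to turn Bridgeland stable objects, for a generic stability condition, into Gieseker stable twisted sheaves. A general variety has no such partners. In its form, with a level $k\gg0$, our theorem resembles Wang's characterisation of Gieseker stability by balanced metrics \cite{Wang}.

Several equations on $X$ itself have been studied. Dervan--McCarthy--Sektnan \cite{DMS} relate $Z$-critical connections on sufficiently smooth bundles to an asymptotic form of stability. Collins--Zhang \cite{CZ} treat the deformed Hermitian Yang--Mills equation for equivariant bundles on certain surfaces. Kryczka--Sheshmani--Yau \cite{KSY} solve a Hermitian--Yang--Mills equation for complexes, but its solvability is a condition on the cohomology sheaves and differs from Bridgeland stability. An axiomatic framework is proposed by Haiden--Katzarkov--Kontsevich--Pandit \cite{HKKP}. On the algebraic side, the moduli spaces for the stability conditions considered here are proper by \cite{LLL} and projective by \cite{MY}.

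Our proof relies on the stability conditions on products of elliptic curves of \cite{Liu,FLZ,LMPSZ}, on their descent to $\PP^N$ in \cite{Li}, and on the theory in families of \cite{BLMNPS,LLL}. We take two ideas from Li's real reduction \cite{Lireal}: central charges are encoded by interlacing polynomials, and the semistable objects of one phase depend only on the corresponding imaginary part. Rescaling by isogenies is used as in \cite{Li}. The boundedness argument in Section \ref{secbound} adapts Mumford's regularity argument \cite{Mum}.

\subsubsection*{Organisation of the paper}
Section \ref{secback} collects what we need about stability conditions. Section \ref{secnahm} defines the transforms and the metric $\omega$. Section \ref{secpull} shows that stability survives the pullback to $A_k$, and Section \ref{seccomp} compares it with slope stability on $T$. Statement (A) is proved in Section \ref{secmain}, and statement (B) in Section \ref{seche}.

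\subsection*{Notation}
We work over $\C$, and functors between derived categories are derived. The upper half plane is $\HH$, and $\arg$ takes values in $(-\pi,\pi)$. We put $H=\sum_jH_j$ and $H_J=\prod_{j\in J}H_j$ for $J\subset\{1,\dots,N\}$. A line bundle on $T$ has \emph{multidegree} $m\in\Z^N$ if its first Chern class is $\sum m_jH_j$; inequalities for $m$ refer to all components. On any abelian variety, $\GG$ is the group of autoequivalences generated by translations and by tensor products with elements of $\Pic^0$.

\section{Background}\label{secback}

\subsection{Stability conditions}
A stability condition $\sigma=(Z,\cP)$ is always numerical and has the support property with respect to a given lattice. The abelian category $\cP(\phi)$ of semistable objects of phase $\phi$ has finite length. Its simple objects are called stable, and its semisimple objects polystable. We write $\cP(>\phi)$, $\cP(I)$ and so on for the objects whose Harder--Narasimhan (HN) factors have phases in the indicated range. The mass $m_\sigma(E)$ is the sum of $|Z|$ over the HN factors. It is additive on direct sums and subadditive on triangles \cite[Proposition 3.3]{Ike}. Masses for stability conditions in one connected component are comparable \cite[Section 8]{Br}. The group $\C$ acts by rescaling $Z$ and shifting all phases.

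\begin{thm}\label{thmab}
The following hold on abelian varieties.
\begin{enumerate}
\item Every stability condition is $\GG$-invariant \cite[Theorem 3.5.1]{Pol}. All skyscraper sheaves are stable of the same phase \cite[Theorem 1.1]{FLZ}.
\item Let $q$ be an isogeny. The preimage under $q_*$ or $q^*$ of a $\GG$-invariant bounded t-structure is a $\GG$-invariant bounded t-structure, and the preimage of a stability condition is a stability condition \cite[Section 2]{Pol}, \cite[Proposition 3.4, Lemma 5.3]{Li}.
\item A stability condition on $T$ is determined by its central charge and the phase of the skyscraper sheaves \cite[Theorem 1.1]{LMPSZ}.
\item On $T$, if $F\in\cP(\phi)$ then $F(-H_j)\in\cP(\le\phi)$ \cite[Lemma 2.3]{Li}.
\end{enumerate}
\end{thm}

\subsection{Products of elliptic curves}
Let $\Lambda=\bigoplus_J\Z H_J$, and let $v(F)\in\Lambda$ be the K\"unneth component of $\ch F$ in $H^{\mathrm{even}}(C,\Z)^{\otimes N}$. Its coordinates are the numbers $\int H_J\ch F$. We write $\Stab(T)$ for the space of stability conditions with respect to $\Lambda$. Tensor products with $\cO(H_j)$, and the Fourier--Mukai transforms in the individual factors, act on $\Lambda$ and normalise $\GG$ \cite{Muk}. For $\bz\in\HH^N$ put
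\[
Z_\bz(F)=-\int_Te^{-\sum z_jH_j}\ch F .
\]
For a single number $z=b+\ai a\in\HH$ we write $Z_z$ for $Z_{(z,\dots,z)}$, and we define the norm $\|v\|_z=\sum_Ja^{|J|}\,|\int H_Je^{-bH}v|$.

\begin{lem}\label{lemfam}
There is a continuous family $\sigma_\bz\in\Stab(T)$, $\bz\in\HH^N$, with central charge $Z_\bz$ and skyscraper sheaves of phase $1$. A line bundle of multidegree $m$ is $\sigma_\bz$-stable of phase
\begin{equation}\label{eqline}
1+\frac1\pi\sum_j\arg(m_j-z_j).
\end{equation}
There is a constant $C_N$ such that, for all $z\in\HH$ and all $\sigma_z$-semistable $F$,
\begin{equation}\label{eqsupp}
\|v(F)\|_z\le C_N|Z_z(F)|.
\end{equation}
\end{lem}

\begin{proof}
The set of $\bz$ for which $\sigma_\bz$ exists is open, and it contains $(\ai,\dots,\ai)$ by \cite[Theorem 5.9]{Liu} and \cite[Theorem 4.5]{LMPSZ}. Twisting by $\cO(H_j)$ shows that it is invariant under $z_j\mapsto z_j\pm1$. Theorem \ref{thmab}(2), for multiplication by $n$ on the $j$-th factor, shows that it is invariant under $z_j\mapsto n^{\pm2}z_j$. These maps generate a group all of whose orbits are dense, so the set is $\HH^N$. Continuity follows from Theorem \ref{thmab}(3) and the deformation theorem.

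A line bundle of multidegree $m$ is the image of a skyscraper sheaf under an autoequivalence acting on $\Lambda$, so it is stable. Its phase differs from \eqref{eqline} by an even integer independent of $\bz$. It has nonzero morphisms to $\cO_y$ and from $\cO_y[-N]$, so the phase lies in $[1-N,1]$. Since \eqref{eqline} takes every value in $(1-N,1)$, the integer is zero.

Choose $C_N$ so that \eqref{eqsupp} holds at $z=\ai$. Both sides transform in the same way under twisting by $\cO(H)$ and under $[n]_*$ and $[n]^*$, so \eqref{eqsupp} holds on a dense set of $z$. A stable object remains stable for nearby $z$, so \eqref{eqsupp} holds for stable objects at every $z$, and hence for semistable ones.
\end{proof}

\subsection{Large volume stability conditions}\label{seclv}
Fix a smooth projective variety $\iota:X\hookrightarrow\PP^N$. We use a small constant $\epsilon>0$ depending on $N$, and a large constant $a_0$ depending on $\iota$; the requirements on them appear in this subsection and in Lemmas \ref{lemc} and \ref{lemrel}. Let $Z:\Lambda\to\C$ be invariant under permutations of the factors, and suppose that
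\begin{equation}\label{eqlv}
|Z(v)-Z_z(v)|\le\epsilon\|v\|_z\quad\text{for all } v\in\Lambda_\R\text{ and some }z=b+\ai a\text{ with }a\ge a_0 .
\end{equation}
By \eqref{eqsupp} and \cite[Theorem 7.1]{Br}, every charge within $2\epsilon$ of $Z_z$ belongs to a stability condition whose slicing has distance less than $1/8$ from that of $\sigma_z$. Let $\sigma_Z=(Z,\cP_Z)$ be the one with charge $Z$, and let $\theta_0\in(\frac78,\frac98)$ be the phase of its skyscraper sheaves.

Let $m_X\ge1$ bound the degrees in a finite graded free resolution of the ideal of $X$. For $0\le m\le m_X$ and $a_0$ large, the twist of $\sigma_Z$ by $\cO(2mH)$ also has charge within $2\epsilon$ of $Z_z$. By Theorem \ref{thmab}(3) it is therefore within $1/4$ of $\sigma_Z$, and
\begin{equation}\label{eqtilt}
\cP_Z(\phi)\otimes\cO(-2mH)\subset\cP_Z(>\phi-1),\qquad 0\le m\le m_X .
\end{equation}

Let $\pi_0:T\to\mathrm{Sym}^N(C/\pm1)=\PP^N$ be the quotient by $(\Z/2)^N\rtimes\mathfrak S_N$, so that $\pi_0^*\cO(1)=\cO(2H)$. This group preserves $\sigma_Z$ by Theorem \ref{thmab}(3). We need the following fact from \cite[Corollary 4.2 and Section 6]{Li}.

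\begin{lem}[Li]\label{lemli}
For $Q\in D^b(T)$, the fibre of the counit $\pi_0^*\pi_{0*}Q\to Q$ is an iterated extension of objects $w^*Q\otimes M^{-1}$, where $w\in(\Z/2)^N\rtimes\mathfrak S_N$ and $M$ is a line bundle of nonzero multidegree $\ge0$.
\end{lem}

Hence $\pi_0^*\pi_{0*}\cP_Z(\phi)\subset\cP_Z(\le\phi)$, and the preimage of $\sigma_Z$ under $\pi_0^*$ is a stability condition on $\PP^N$ \cite[Proposition 3.4]{Li}. By \eqref{eqtilt}, its preimage under $\iota_*$ is a stability condition on $X$ \cite[Theorem 6.5]{Li}, \cite[Corollary 2.2.2]{Pol}.

\begin{definition}\label{deflv}
A \textbf{large volume stability condition} on $X$ is one obtained in this way:
\[
\cP_\sigma(\phi)=\{E:\pi_0^*\iota_*E\in\cP_Z(\phi)\},\qquad Z_\sigma(E)=Z(\pi_0^*\iota_*E).
\]
\end{definition}

For $Z=Z_z$ these are the stability conditions of \cite{Li,LLL}, with charge a positive multiple of $-\int_{\PP^N}e^{-zh/2}\ch(\iota_*E)$, where $h$ is the hyperplane class. The definition also includes their small deformations with respect to the lattice of Hilbert polynomials.

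\subsection{Stability conditions in families}
We use the notion of a stability condition over a base from \cite{BLMNPS} only through the following results.

\begin{thm}\label{thmfam}
Let $\mathcal Y\subset\PP^M\times U$ be smooth and projective over a smooth quasi-projective variety $U$.
\begin{enumerate}
\item For $\im z$ large, the stability conditions on the fibres induced as above from $\sigma_z$ on $C^M$ form a stability condition over $U$ \cite[Theorem 1.1 and the explicit family described after it]{LLL}.
\item For a stability condition over $U$, being stable (resp.\ semistable) of a given phase is an open condition in families of objects \cite[Section 20]{BLMNPS}.
\item Suppose that $\|v(F)\|\le C|Z(F)|$ for all semistable objects on all fibres, and that $\|Z'-Z\|<1/C$. Then the segment from $Z$ to $Z'$ lifts to a path of stability conditions over $U$ \cite[Theorem 22.2]{BLMNPS}.
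\item For a large volume stability condition on $X$, the stack of semistable objects of given class and phase has a proper good moduli space \cite[Section 1.1]{LLL}. In particular it is universally closed.
\end{enumerate}
\end{thm}

\section{The Nahm transforms}\label{secnahm}

\subsection{Abelian varieties with few algebraic classes}
Write $C=\C/(\Z+\varpi\Z)$. A rational symmetric $N\times N$ matrix $B$ has \emph{level} $k$ if the denominators $\ell_{ij}$ of its entries $B_{ij}$, $i\le j$, are distinct primes larger than $k$. For such $B$ let
\[
A_B=\C^N/\big(\Z^N+(\varpi+B)\Z^N\big),\qquad n=\prod_{i\le j}\ell_{ij}.
\]
Multiplication by $n$ on $\C^N$ defines an isogeny $p:T\to A_B$. We identify the rational cohomology of $A_B$ with that of $T$ by means of constant forms on $\C^N$. Then $H$ is the principal polarisation of $A_B$, and $\ch([n]_*p^*G)=n^{2N}\ch G$.

\begin{lem}\label{lemlat}
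For $G\in D^b(A_B)$ the numbers $\int H_J\ch G$ are integers. For $i<j$ not in $J$,
\[
\int H_iH_J\ch G\equiv\int H_jH_J\ch G\pmod{\ell_{ij}} .
\]
\end{lem}

\begin{proof}
Write points of $\C^N$ as $\xi+\varpi\eta$ with $\xi,\eta\in\R^N$, so that $H_i=d\xi_i\wedge d\eta_i$. An integral basis of $H^1(A_B)$ is given by $d\xi-B\,d\eta$ and $d\eta$. Let $D_B$ be the derivation of the exterior algebra with $D_B\,d\xi=B\,d\eta$ and $D_B\,d\eta=0$. A class $x$ is integral on $A_B$ if and only if $e^{D_B}x$ is integral on $T$.

The class $x=\ch G$ is integral on $A_B$, as is every Chern character on a torus. It is also a Hodge class on $T$. The Hodge group of $C$ is $\mathrm{SL}_2$, so each monomial of $x$ has as many factors $d\xi$ as factors $d\eta$. The terms $D_B^rx/r!$ therefore involve disjoint sets of monomials, and both $x$ and $D_Bx$ are integral on $T$. This proves the first claim.

Write $D_B=\sum_{i\le j}B_{ij}D_{ij}$, where the derivations $D_{ij}$ preserve $H^*(T,\Z)$. The primes are distinct, so $D_{ij}x$ is divisible by $\ell_{ij}$. For $y=d\xi_i\wedge d\xi_j\wedge H_J$ we have $D_{ij}y=(H_i-H_j)H_J$. As $D_{ij}$ kills the top degree,
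\[
\int(H_i-H_j)H_J\,x=-\int y\wedge D_{ij}x\equiv0\pmod{\ell_{ij}}.\qedhere
\]
\end{proof}

Consider the moduli space of principally polarised abelian varieties $(A,H)$ of dimension $N$ with symplectic level $3$ structure. Its universal family carries a canonical line bundle $\mathcal L$ of class $2H$, which restricts to $\cO(2H)$ on $T$. Take an affine neighbourhood of $T$ over which the direct images of $\mathcal L$ and $\mathcal L^2$ are trivial. Let $U$ be the variety of pairs consisting of a member $A$ of this neighbourhood and $N+1$ sections of $\mathcal L|_A$ with no common zero. It is smooth and irreducible. Each $u\in U$ gives a finite morphism $\pi_u:A_u\to\PP^N$, and $\pi_0$ comes from a point $u_0\in U$.

\begin{lem}\label{lemseq}
There are points $u_k\in U$, $k\ge1$, such that $A_{u_k}=A_{B_k}$ with $B_k$ of level $k$, and every proper Zariski closed subset of $U$ contains $u_k$ for only finitely many $k$.
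\end{lem}

\begin{proof}
Matrices of level $k$ are dense among real symmetric matrices. A holomorphic function near $\varpi\cdot\mathrm{Id}$ in the Siegel space which vanishes at $\varpi+B$ for all small real $B$ is zero. So the points of $U$ lying over matrices of level $k$ are Zariski dense.

Embed $U$ in a projective space and choose $u_k$ inductively among these points, subject to the following finitely many open conditions. For each $d\le k$ and each subset of $\{u_1,\dots,u_{k-1}\}$, if some form of degree $d$ vanishes on the subset but not on $U$, then some such form is nonzero at $u_k$. A form of degree $d$ which is nonzero on $U$ then vanishes at fewer of the points $u_k$, $k\ge d$, than the dimension of the space of forms of degree $d$.
\end{proof}

We fix such a sequence once and for all. We write $A_k$, $\pi_k$, $p_k$, $n_k$ for the associated data, and put $f_k=\pi_k\circ p_k$ and $d_k=n_k^{2N}$.

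\begin{definition}
For integers $s_1<\dots<s_N$ let $\Theta=\Phi\circ(-\otimes\cO(-\sum s_jH_j))$ and $\Psi_k=\Theta\,[n_k]_*\,p_k^*$. The $k$-th \textbf{Nahm transform} is
\[
\cN_k=\Psi_k\,\pi_k^*\,\iota_*:D^b(X)\longrightarrow D^b(T).
\]
We write $\cD_k\subset D^b(T)$ for the essential image of $\Psi_k:D^b(A_k)\to D^b(T)$.
\end{definition}

On $\Lambda_\R$ the functor $\Theta$ sends $e^{\sum x_jH_j}$ to $\prod_j(x_j-s_j-H_j)$. We call a class \textbf{diagonal} if it lies in the span of the classes
\[
e(x):=\Theta(e^{xH})=\prod_j(x-s_j-H_j),\qquad x\in\R .
\]
The classes $e^{xH}$ span the permutation invariant part of $\Lambda_\R$.

\begin{lem}\label{lemformal}
The following hold.
\begin{enumerate}
\item If $G\in\cD_k$ then $v(G)\in d_k\Lambda$. Given $R$, for all large $k$ every $G\in\cD_k$ with $\|v(G)\|\le Rd_k$ has diagonal class.
\item $\cD_k$ is closed under the truncations of any $\GG$-invariant bounded t-structure. In particular it is closed under taking HN factors for any stability condition on $T$.
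\item Let $V=\Psi_k(G)$ be a sheaf. Let $V'\subset V$ be a subsheaf which contains the image of every morphism $\gamma V'\to V$, $\gamma\in\GG$. Then $V'\to V\to V/V'$ is the image under $\Psi_k$ of a triangle $G'\to G\to G''$.
\end{enumerate}
\end{lem}

\begin{proof}
The first item is Lemma \ref{lemlat}, and the second is Theorem \ref{thmab}(2). For the third, $\Psi_k$ has the left adjoint $\Psi'=p_{k*}[n_k]^*\Theta^{-1}$, and $\Psi_k\Psi'$ is a finite direct sum of elements of $\GG$. So $\Psi'V'$ and $G$ lie in the heart $\Psi_k^{-1}(\mathrm{Coh}\,T)$. Let $G'$ be the image of the adjoint morphism $\Psi'V'\to G$ in this heart. Then $\Psi_kG'$ is the image of $\Psi_k\Psi'V'\to V$. It contains $V'$ by adjunction, and it lies in $V'$ by hypothesis.
\end{proof}

\subsection{The K\"ahler metric}
Let $\sigma$ be a large volume stability condition, defined by $Z$. The polynomial $p_\sigma(x)=Z(e^{xH})$ satisfies $|p_\sigma(x)+(x-z)^N|\le\epsilon(a+|x-b|)^N$ for $x\in\C$. If $\epsilon<5^{-N}$, it has degree $N$ and its roots $z_1,\dots,z_N$ have imaginary part greater than $a/2$. For real $x$ we have
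\begin{equation}\label{eqbeta}
p_\sigma(x)=|p_\sigma(x)|\,e^{\ai\pi(\beta_\sigma(x)-N)},\qquad\beta_\sigma(x):=\theta_0+\frac1\pi\sum_i\arg(z_i-x).
\end{equation}
Define the open interval
\[
I(\sigma,s)=\{\phi\in\R:\ j-1<\beta_\sigma(s_j)-\phi<j\ \text{ for }j=1,\dots,N\}.
\]
Put $S(x)=\prod_j(x-s_j)$ and $P_\phi(x)=\im(e^{-\ai\pi\phi}p_\sigma(x))$. For $\phi\in I(\sigma,s)$ the roots of these two real polynomials interlace. We define $c_j$ and $\mu_\phi$ by the partial fraction expansion
\begin{equation}\label{eqc}
\frac{P_\phi(x)}{S(x)}=-\mu_\phi-\sum_j\frac{c_j}{x-s_j}.
\end{equation}

\begin{lem}\label{lemc}
Every $\phi\in[\frac12,\frac32]$ lies in $I(\sigma,s)$ for some integers $s_1<\dots<s_N$. If $\phi\in I(\sigma,s)$, then all $c_j$ are positive.
\end{lem}

\begin{proof}
The function $\beta_\sigma$ increases from $\theta_0$ to $\theta_0+N$, with derivative at most $2N/(\pi a)<1$. The preimage of $(\phi+j-1,\phi+j)$ is therefore an interval of length greater than one, and it contains an integer $s_j$. Next, $c_j=-P_\phi(s_j)/S'(s_j)$. By \eqref{eqbeta} the sign of $P_\phi(s_j)$ is $(-1)^{N+j-1}$, and that of $S'(s_j)$ is $(-1)^{N-j}$.
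\end{proof}

Let $\omega_j$ be the flat form in the class $H_j$, and set
\[
\omega=\omega_{\sigma,\phi}:=(c_1\cdots c_N)^{1/(N-1)}\sum_j\frac{\omega_j}{c_j}.
\]
Then $\deg V=\int c_1(V)\,\omega^{N-1}/(N-1)!$ equals $\sum_jc_j\deg_jV$, where $\deg_j$ is the degree on the $j$-th factor of $T$. Slopes $\mu=\deg/\rk$ always refer to $\omega$. The class $e(x)$ has rank $S(x)$, and $\deg_je(x)=-S(x)/(x-s_j)$. Thus \eqref{eqc} says
\begin{equation}\label{eqdeg}
\rk e(x)=S(x),\qquad\deg e(x)-\mu_\phi\rk e(x)=P_\phi(x).
\end{equation}

\section{Pullback to abelian varieties}\label{secpull}

Let $\rho_k$ be the preimage of $\sigma_Z$ under $[n_k]_*p_k^*$. Equivalently, it is the preimage of $\Theta\sigma_Z$ under $\Psi_k$. This section proves the following.

\begin{prop}\label{proppull}
Let $\sigma$ be a large volume stability condition, and let $E,E'\in\cP_\sigma(\phi)$ for some $\phi\in\R$.
\begin{enumerate}
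\item For all large $k$, depending on $E$ only through its class, $\pi_k^*\iota_*E$ is $\rho_k$-semistable of phase $\phi$.
\item If $E$ is polystable, then $\pi_k^*\iota_*E$ is $\rho_k$-polystable for all large $k$.
\item $\cN_k$ is injective on $\Hom(E,E'[1])$ for every $k$.
\end{enumerate}
\end{prop}

We treat $\iota_*$ first, then $\pi_0^*$, and finally deform $u_0$ to $u_k$. In this section $\cP$ denotes the slicing on whichever of $X$, $\PP^N$ and $T$ is concerned.

\subsection{Pushforward to projective space}

\begin{lem}\label{lemiota}
The functor $\iota_*$ preserves stability, and it is injective on $\Hom(E,E'[1])$ for $E,E'\in\cP(\phi)$.
\end{lem}

\begin{proof}
For $F\in\cP(\phi)$ on $\PP^N$ there is a triangle $F\to\iota_*\iota^*F\to F\otimes\mathcal I_X[1]$. Its last term lies in $\cP(>\phi)$, by \eqref{eqtilt} and the free resolution of $\mathcal I_X$. Hence $\iota^*F\in\cP(\ge\phi)$. If $F'$ is the HN factor of $\iota^*F$ of phase $\phi$, the same triangle shows that $F\to\iota_*F'$ is an epimorphism in $\cP(\phi)$.

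Let $E$ be stable. A nonzero morphism $F\to\iota_*E$ is the composite of $F\to\iota_*F'$ with $\iota_*$ of a nonzero morphism $F'\to E$. Both are epimorphisms, so $\iota_*E$ is stable.

Let $K$ be the fibre of $\iota^*\iota_*E\to E$. Then $\iota_*K\cong\iota_*E\otimes\mathcal I_X[1]$, so $K\in\cP(>\phi)$. The kernel of $\Hom(E,E'[1])\to\Hom(\iota^*\iota_*E,E'[1])$ is a quotient of $\Hom(K,E')=0$.
\end{proof}

\subsection{Pullback to the product of elliptic curves}

\begin{lem}\label{lemstrict}
Let $Q\in D^b(T)$ be stable of phase $\phi$, with support not contained in a fibre of $\pr_j:T\to C$. Then $Q(-H_j)\in\cP(<\phi)$.
\end{lem}

\begin{proof}
By Theorem \ref{thmab}(4) it suffices to show that $\Hom(F,Q(-H_j))=0$ for $F$ stable of phase $\phi$. We regard $\Pic^0(C)$ as a subgroup of $\Pic^0(T)$ through $\pr_j$.

There is $\alpha\in\Pic^0(C)$ with $\Hom(F,Q\otimes\alpha)=0$. Otherwise $Q\otimes\alpha\cong Q$ for all $\alpha$. The direct images on $C$ of the sheaves $\mathcal H^i(Q)(lH)$ would then be $\Pic^0(C)$-invariant, hence of rank zero, as one sees by taking determinants. So $Q$ would be supported on finitely many fibres, and on a single one since it is indecomposable.

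Write $\pr_{j*}(F^\vee\otimes Q)=\bigoplus_iK^i[-i]$ with sheaves $K^i$ on $C$. For all $\alpha'\in\Pic^0(C)$ we have $H^0(K^{-1}\otimes\alpha')\subset\Hom(F,Q\otimes\alpha'[-1])=0$. So $K^{-1}$ is a bundle with negative HN slopes. Since $H^1(K^{-1}\otimes\alpha)\subset\Hom(F,Q\otimes\alpha)=0$, it is zero. Since $H^0(K^0\otimes\alpha)=0$, the sheaf $K^0$ is locally free and has no sections after a twist of degree $-1$. This is the required vanishing.
\end{proof}

\begin{lem}\label{lempi}
Let $F\in D^b(\PP^N)$ be stable, with at least two points in its support. Then $\pi_0^*g^*F$ is stable of the same phase for some $g\in\mathrm{GL}_{N+1}$.
\end{lem}

\begin{proof}
The connected group $\mathrm{GL}_{N+1}$ preserves the stability condition \cite[Theorem 3.5.1]{Pol}. The image under $\pi_0$ of a fibre of $\pr_j$ is the hyperplane of divisors on $\PP^1$ through a given point. Two disjoint divisors lie on no common hyperplane of this kind. After replacing $F$ by some $g^*F$ we may thus assume that no such hyperplane contains its support.

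Let $\phi$ be the phase of $F$, and let $Q$ be a stable quotient of $\pi_0^*F$ in $\cP(\phi)$. We have $\pi_{0*}Q\in\cP(\le\phi)$. The adjoint morphism $F\to\pi_{0*}Q$ is nonzero and $F$ is stable, so its cone $K$ also lies in $\cP(\le\phi)$.

Suppose that $Q$ is supported on a fibre of some $\pr_j$. A local equation of the fibre acts on $Q$ as a noninvertible endomorphism, hence as zero. So the equation $\lambda$ of the corresponding hyperplane annihilates $\pi_{0*}Q$, and $\lambda:F(-1)\to F$ factors through $K[-1]\in\cP(\le\phi-1)$. By \eqref{eqtilt} it vanishes. Then $F$ is supported on the hyperplane, which we excluded.

By Lemmas \ref{lemli} and \ref{lemstrict} and Theorem \ref{thmab}(4), the fibre of $\pi_0^*\pi_{0*}Q\to Q$ now lies in $\cP(<\phi)$. Let $Q'\in\cP(\phi)$ be the kernel of $\pi_0^*F\to Q$. The composite $Q'\to\pi_0^*F\to\pi_0^*\pi_{0*}Q$ lifts to this fibre, so it vanishes. Hence $Q'\to\pi_0^*F$ lifts to $\pi_0^*K[-1]\in\cP(<\phi)$, and $Q'=0$.
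\end{proof}

\subsection{Proof of Proposition \ref{proppull}}
Being permutation invariant, $Z$ is a linear combination of the numbers $\int H^l\ch$. It therefore makes sense on every $A_u$.

\begin{lem}\label{lemrel}
There is a stability condition $(\rho_u)$ over $U$ with central charge $Z$, such that $\rho_{u_0}=\sigma_Z$ and $\rho_{u_k}$ has the same slicing as $\rho_k$.
\end{lem}

\begin{proof}
Embed the family in $\PP^M\times U$ by $\mathcal L^2$, where $M=4^N-1$, and apply Theorem \ref{thmfam}(1) with parameter $z/2$. By Grothendieck--Riemann--Roch, the resulting charge is, up to a positive factor,
\[
\widetilde Z(G)=-\int e^{-zH}\gamma\,\ch G,\qquad\gamma=\Big(\frac{1-e^{-4H}}{4H}\Big)^{M+1}.
\]
Use the norm $\|G\|=\sum_la^l|\int H^le^{-bH}\ch G|$. Multiplication by $\gamma-1$ has operator norm $O(1/a)$. So \eqref{eqsupp} on $C^M$ gives $\|G\|\le C'|\widetilde Z(G)|$ for semistable objects on all closed fibres, hence on all fibres by openness, with $C'$ depending only on $N$. Also $\|Z-\widetilde Z\|\le\epsilon+O(1/a)$. For $\epsilon$ small and $a_0$ large, Theorem \ref{thmfam}(3) gives $(\rho_u)$. Skyscraper sheaves stay stable along the path, and they end with phase $\theta_0$.

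Theorem \ref{thmab}(3) now gives $\rho_{u_0}=\sigma_Z$. The preimage of $\rho_{u_k}$ under $p_{k*}[n_k]^*$ is a stability condition on $T$ with charge $d_kZ$ and skyscraper sheaves of phase $\theta_0$. So it has the slicing of $\sigma_Z$. The composite $p_{k*}[n_k]^*[n_k]_*p_k^*$ is a direct sum of elements of $\GG$, and the last claim follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{proppull}]
(1) Let $\mathfrak M$ be the stack of objects of $\cP_\sigma(\phi)$ in the given class. The pairs $(E,u)$ for which $\pi_u^*\iota_*E$ is not $\rho_u$-semistable of phase $\phi$ form a closed subset of $\mathfrak M\times U$. Its image in $U$ is closed by Theorem \ref{thmfam}(4), and it misses $u_0$. Apply Lemma \ref{lemseq}.

(2) We may assume that $E$ is stable, so that $F=\iota_*E$ is stable by Lemma \ref{lemiota}. If $F$ is supported at one point, it is a shifted skyscraper sheaf. Then $\pi_u^*F$ is a sum of skyscraper sheaves with the same shift, for $u$ in a nonempty open set. Otherwise Lemma \ref{lempi} gives a point $u$ at which $\pi_u^*F$ is stable, and Theorem \ref{thmfam}(2) gives an open set of them. Apply Lemma \ref{lemseq} again.

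(3) Pullback by a finite flat morphism and pushforward by an isogeny are faithful, since the relevant unit or counit splits. So the claim follows from Lemma \ref{lemiota}.
\end{proof}

\section{Comparison with slope stability}\label{seccomp}

Fix $\sigma$, $s$ and $\phi\in I(\sigma,s)$. Let $m(G)$ denote the mass for $\Theta\sigma_Z$, and put
\[
\cD_k(R)=\{G\in\cD_k:\ m(G)\le Rd_k\}.
\]
We say that a statement about $G$ holds \textbf{eventually} if for every $R$ there is $k_0$ such that it holds for all $G\in\cD_k(R)$ with $k\ge k_0$.

By the support property and Lemma \ref{lemformal}(1), the classes $v(G)/d_k$ with $G\in\cD_k(R)$ lie in a finite set independent of $k$, and they are eventually diagonal. All stability conditions below lie in one connected component. For any one of them, the truncations and HN factors of objects of $\cD_k(R)$ lie in $\cD_k(R')$, with $R'$ independent of $k$. A statement which holds eventually may therefore be applied to them too.

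\begin{prop}\label{propcomp}
There is $\tau\in\Stab(T)$ whose charge on diagonal classes is
\begin{equation}\label{eqtau}
Z_\tau=\rk+\ai\,(\deg-\mu_\phi\rk),
\end{equation}
and for which the following hold eventually.
\begin{enumerate}
\item $G\in\cP_{\Theta\sigma_Z}(>\phi)$ if and only if $G\in\cP_\tau(>0)$. The same holds with $\ge$, $<$ or $\le$ in place of $>$.
\item $G$ is a vector bundle if and only if $G\in\cP_\tau((-\frac12,\frac12))$. In that case its HN filtrations for $\tau$ and for slope stability agree.
\item If $G=\Psi_k(G_0)$ with $G_0$ polystable of phase $\phi$ for $\rho_k$, then $G$ is a slope polystable vector bundle.
\end{enumerate}
\end{prop}

\subsection{Preliminaries}
We first show that objects of bounded mass see only the restriction of the central charge to diagonal classes.

\begin{lem}\label{lemmove}
Let $\tau_t$ and $\tau_t'$, $0\le t\le1$, be paths in the connected component of $\Theta\sigma_Z$, with charges $Z_t$ and $Z'_t$.
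\begin{enumerate}
\item Suppose that $\im(e^{-\ai\pi\psi}Z_t)$ is independent of $t$ on diagonal classes. Then eventually $G\in\cP_{\tau_0}(>\psi)$ if and only if $G\in\cP_{\tau_1}(>\psi)$, and likewise for $\ge$, $<$ and $\le$.
\item Suppose that $\tau_0=\tau_0'$, and that $Z_t=Z_t'$ on diagonal classes for all $t$. Then eventually $G$ has the same HN filtration, with the same phases, for $\tau_1$ and $\tau_1'$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider two stability conditions $(Z,\cP)$ and $(Z',\cP')$ for which eventually the largest phases of $G$ differ by at most $1/10$, and so do the smallest. Suppose that $\im(e^{-\ai\pi\psi}Z)=\im(e^{-\ai\pi\psi}Z')$ on diagonal classes. Let $G\in\cP(>\psi)$, and take the triangle $G'\to G\to G''$ with $G'\in\cP'(>\psi)$ and $G''\in\cP'((\psi-\frac1{10},\psi])$. Both $G$ and $G'[1]$ lie in $\cP(>\psi)$, so $G''\in\cP((\psi,\psi+\frac1{10}])$. If $G''\ne0$, then
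\[
\im(e^{-\ai\pi\psi}Z(G''))>0\ge\im(e^{-\ai\pi\psi}Z'(G'')).
\]
This is impossible once the class of $G''$ is diagonal. So $G\in\cP'(>\psi)$. The other three cases are proved in the same way, and the bound on $k$ does not depend on $\psi$.

Now divide $[0,1]$ into finitely many steps, on each of which the slicings move by less than $1/20$. Item (1) follows by applying the above to each step. For (2), suppose that the conclusion holds at the start of a step. Then at its end the two stability conditions satisfy the hypotheses above for every $\psi$, so the conclusion holds there.
\end{proof}

Let $\cS$ be the set of stability conditions $\tau=\Theta(\sigma_\bz\cdot\lambda)$ with $\bz\in\HH^N$ and $\lambda\in\C$. For such $\tau$, the polynomial $p_\tau(x)=Z_\tau(e(x))$ has roots $z_1,\dots,z_N$. Define $\beta_\tau$ as in \eqref{eqbeta}, with $\theta_0$ replaced by the phase of skyscraper sheaves for $\sigma_\bz\cdot\lambda$. We use four facts.

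\begin{enumerate}
\item[(a)] A path of polynomials of degree $N$ with roots in $\HH$, starting at $p_\tau$, lifts to a path in $\cS$ starting at $\tau$. Indeed the roots can be chosen continuously.
\item[(b)] Permuting $z_1,\dots,z_N$ eventually does not change HN filtrations or phases. To see this, apply Lemma \ref{lemmove}(2) to the segments joining $(\ai,\dots,\ai)$ to $\bz$ and to its permutation.
\item[(c)] Let $\theta(\tau)$ be the $\tau$-phase of skyscraper sheaves. Since $\Theta(\cO(\sum s_jH_j)[N])$ is a skyscraper sheaf, \eqref{eqline} gives, for every $t\in\R$,
\begin{equation}\label{eqtheta}
\theta(\tau)=\beta_\tau(t)+\frac1\pi\sum_i\big(\arg(z_i-s_i)-\arg(z_i-t)\big).
\end{equation}
\item[(d)] The charge of $\tau$ is proportional to $Z_{\mathbf w}$, where $w_j=-1/(z_j-s_j)$. So $\tau\in\sigma_{\mathbf w}\cdot\C$ by Theorem \ref{thmab}(3). By \eqref{eqline}, the $\tau$-phase of a line bundle of multidegree $m$ tends to $\theta(\tau)$ as all $m_j\to+\infty$, and to $\theta(\tau)-N$ as all $m_j\to-\infty$.
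\end{enumerate}

\begin{lem}\label{lemtau}
There is $\tau\in\cS$ which satisfies \eqref{eqtau} and Proposition \ref{propcomp}(1), and has $\beta_\tau(s_j)=j-\frac12$ for all $j$.
\end{lem}

\begin{proof}
Apply Lemma \ref{lemmove}(2) to the path from $\Theta\sigma_z$ to $\Theta\sigma_Z$ over the segment from $Z_z$ to $Z$, and to the lift to $\cS$ of the corresponding path of polynomials. After lowering all phases by $\phi$, we may thus replace $\Theta\sigma_Z$ by $\tau_0\in\cS$ with $\beta_{\tau_0}=\beta_\sigma-\phi$ and $p_{\tau_0}=Q+\ai P_\phi$, where $Q$ is a real polynomial.

Put $Q_t=(1-t)Q+tS$, and consider the Wronskian $Q_tP_\phi'-Q_t'P_\phi$. At $t=0$ it is $\pi|p_\sigma|^2\beta_\sigma'$. At $t=1$ it is $S^2\sum c_j(x-s_j)^{-2}$ by \eqref{eqc}. Both are positive on $\R$ and of degree $2N-2$, so the same holds for all $t$. Hence $Q_t+\ai P_\phi$ has degree $N$ and no real root, and by continuity its roots stay in $\HH$.

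Lift this path to $\cS$, and let $\tau$ be its end point. Then \eqref{eqtau} follows from \eqref{eqdeg}, and Proposition \ref{propcomp}(1) from Lemma \ref{lemmove}(1). Since $P_\phi(s_j)\ne0$, the value $\beta(s_j)$ stays in $(j-1,j)$ along the path. At the end $p_\tau(s_j)$ is purely imaginary, so $\beta_\tau(s_j)=j-\frac12$.
\end{proof}

\subsection{Strategy of the proof of Proposition \ref{propcomp}}
From now on $\tau$ is as in Lemma \ref{lemtau}. Call $G\in D^b(T)$ \emph{$m_0$-acyclic} if $H^i(T,G\otimes M)=0$ for all $i>0$ and all line bundles $M$ of multidegree $\ge m_0$. By Serre's theorem such an object lies in $D^{\le0}$. If $G^\vee$ is $m_0$-acyclic, then $G$ is locally a complex of free modules in degrees $\ge0$. If both are, then $G$ is a vector bundle.

The remaining items of Proposition \ref{propcomp} follow from two estimates. The first passes from $\tau$ to sheaves.

\begin{prop}\label{propvan}
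For every $R$ there is $m_0$ such that the following holds for all large $k$ and all $G\in\cD_k(R)$. If $G\in\cP_\tau(>-\frac12)$, then $G$ is $m_0$-acyclic. If $G\in\cP_\tau(<\frac12)$, then $G^\vee$ is $m_0$-acyclic.
\end{prop}

The second shows that destabilising subsheaves have bounded mass, so that the first applies to them.

\begin{prop}\label{propbound}
For all $R$ and $m_0$ there is $R'$, independent of $k$, with the following property. Let $V\in\cD_k(R)$ be a vector bundle with $V$ and $V^\vee$ both $m_0$-acyclic. Let $0\to V'\to V\to V''\to0$ be exact, with $V',V''\in\cD_k$, with $V''$ torsion-free, and with $\deg V'\ge-Rd_k$. Then $V',V''\in\cD_k(R')$.
\end{prop}

\subsection{Proof of Proposition \ref{propvan}}
The point is that a permutation of the roots preserves the phase of $G$, by (b), but changes the phase of skyscraper sheaves, by (c).

Passing to HN factors and shifting, we may assume that $G\in\cP_\tau(\psi)$, with $\psi\in(-\frac12,\frac12]$ for the first claim and $\psi\in[-\frac12,\frac12)$ for the second. Only finitely many values of $\psi$ occur, so we may fix one.

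Write $e^{-\ai\pi\psi}p_\tau=Q+\ai P$ with real polynomials $Q$ and $P$. As a form of degree $N$, the polynomial $P$ has $N$ simple zeros $t_1,\dots,t_N\in\R\cup\{\infty\}$, which we label so that $\beta_\tau(t_j)=\psi+j$ for $j<N$. Since $\beta_\tau(s_j)=j-\frac12$, their positions are as follows.
\begin{itemize}
\item If $|\psi|<\frac12$, then $s_j<t_j<s_{j+1}$ for $j<N$, and $t_N\notin[s_1,s_N]$.
\item If $\psi=\frac12$, then $t_j=s_{j+1}$ for $j<N$, and $t_N=s_1$.
\item If $\psi=-\frac12$, then $t_j=s_j$ for all $j$.
\end{itemize}

For $0<\delta\le1$ the polynomial $e^{\ai\pi\psi}(\delta Q+\ai P)$ has degree $N$ and no real root, so its roots $\zeta_j(\delta)$ lie in $\HH$. Label them so that $\zeta_j\to t_j$ as $\delta\to0$. We have $\zeta_1=t_1+\ai\,\delta\,Q(t_1)/P'(t_1)+O(\delta^2)$, and so $\arg(\zeta_1-t_1)\to\pi/2$.

Lift this path to $\cS$, starting at $\tau$, and then put the roots in any order $z_1,\dots,z_N$. Call the result $\tau_\delta$. For fixed $\delta$, eventually $G\in\cP_{\tau_\delta}(\psi)$, by Lemma \ref{lemmove}(1) and (b). By continuity $\beta_{\tau_\delta}(t_1)=\psi+1$. Hence \eqref{eqtheta} reads
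\[
\theta(\tau_\delta)-\psi=1+\sum_i\kappa_i,\qquad\kappa_i=\frac1\pi\big(\arg(z_i-s_i)-\arg(z_i-t_1)\big).
\]
If $z_i$ tends to a point outside the closed segment between $t_1$ and $s_i$, then $\kappa_i\to0$. If it tends to a point of $(t_1,s_i)$, then $\kappa_i\to1$.

Suppose that $\psi>-\frac12$, and take $z_i=\zeta_i$. Then $\kappa_1\to-\frac12$ and $\kappa_i\to0$ for $i\ge2$. So $\theta(\tau_\delta)-\psi\to\frac12$, and we fix $\delta$ with $\theta(\tau_\delta)<\psi+1$. By (d) there is $m_0$ such that $M^{-1}$ has phase less than $\psi+1-N$ whenever $M$ has multidegree $\ge m_0$. For $i\ge1$, Serre duality gives
\[
H^i(G\otimes M)^\vee=\Hom(G,M^{-1}[N-i])=0 .
\]

Suppose that $\psi<\frac12$, and take $z_1=\zeta_N$ and $z_i=\zeta_{i-1}$ for $i\ge2$. Then $\kappa_1\to0$, $\kappa_2\to\frac12$, and $\kappa_i\to1$ for $i\ge3$. So $\theta(\tau_\delta)-\psi\to N-\frac12$. For a small fixed $\delta$ and large $m_0$, every $M$ of multidegree $\ge m_0$ has phase greater than $\psi+N-1$. For $i\ge1$ we get
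\[
H^i(G^\vee\otimes M)^\vee=\Hom(M,G[N-i])=0 .
\]
This proves both claims.\qed

\subsection{Proof of Proposition \ref{propbound}}\label{secbound}
We write $O(d_k)$ for a quantity bounded by $d_k$ times a constant independent of $k$, $V$ and $V'$. The integers $m_1$, $m_J$, $l_0$, $l_1$ below are independent of these too. For $J\subset\{1,\dots,N\}$, let $Y_J$ denote a very general translate of the subtorus $C^J\subset T$. The sequence remains exact on $Y_J$, and $V''|_{Y_J}$ is torsion-free.

If $M$ has multidegree $\ge m_0$, then $V\otimes M|_{Y_J}$ has no higher cohomology, by the Koszul resolution of $Y_J$. For a fixed multidegree its $h^0$ is therefore a fixed linear function of $v(V)$, and so it is $O(d_k)$.

\medskip
Step 1: integrality. Let $W\in\cD_k$, and let $M$ be a very general line bundle of a given multidegree $m$. We claim that
\begin{equation}\label{eqint}
h^i(Y_J,W\otimes M)\in d_k\Z .
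\end{equation}
Let $\Xi$ be the twist by $\cO(\sum m_jH_j)$ followed by the Fourier--Mukai transform in the factors indexed by $J$. By base change, the number in \eqref{eqint} is the rank of $\mathcal H^i(\Xi W)$. By Lemma \ref{lemformal}(2), the object $\Xi^{-1}\mathcal H^i(\Xi W)$ lies in $\cD_k$, so its class lies in $d_k\Lambda$. As $\Xi$ preserves $\Lambda$, the claim follows.

\medskip
Step 2: sections of $V''$. On the curves $Y_{\{j\}}$, the HN slopes of $V$ lie in $[-m_0,m_0]$. Hence $\deg_jV'\le O(d_k)$ for each $j$. Since $\sum c_j\deg_jV'\ge-Rd_k$ and $c_j>0$, all the numbers $|\deg_jV'|$ and $|\deg_jV''|$ are $O(d_k)$.

For $M$ of degree $m_0$ on $Y_{\{j\}}$, the bundle $V''\otimes M$ has no $H^1$ on this curve, so its $h^0$ is $O(d_k)$. On an elliptic curve, the generic value of this $h^0$ drops strictly each time the degree of $M$ is lowered, until it is zero. By \eqref{eqint} each drop is at least $d_k$. So the HN slopes of $V''|_{Y_{\{j\}}}$ are less than some $m_1>0$.

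Now let $j\in J$, and let $M$ have multidegree $(m_j)\ge0$. A section of $V''\otimes M$ on $Y_J$ which vanishes on $m_j+m_1$ very general fibres of $\pr_j$ vanishes on the very general curve in direction $j$, and so it is zero. Induction on $|J|$ gives, for each fixed multidegree,
\begin{equation}\label{eqh0}
h^0(Y_J,V''\otimes M)=O(d_k).
\end{equation}

\medskip
Step 3: regularity of $V'$. We show by induction on $|J|$ that there is $m_J$ such that $H^i(Y_J,V'\otimes M)=0$ for $i>0$ and very general $M$ of any multidegree $\ge m_J$. This is clear for $J=\emptyset$.

Let $\cO(1)=\cO(3H)|_{Y_J}$, which is very ample, and let $W=V'|_{Y_J}\otimes\alpha$ with $\alpha\in\Pic^0(Y_J)$ very general. Choose $D\in|\cO(1)|$ consisting of three very general fibres of $\pr_j$ for each $j\in J$. The sheaf $W(l)|_D$ is an iterated extension of restrictions of $V'$ to these fibres, twisted by very general line bundles of multidegree $\ge3l-3$. By induction, $W|_D$ is $l_0$-regular for some $l_0\ge|m_0|$.

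By \cite[Lecture 14]{Mum}, for $l\ge l_0$ we then have $H^i(W(l))=0$ for $i\ge2$, and $h^1(W(l))$ decreases strictly with $l$ until it is zero. By \eqref{eqh0},
\[
h^1(W(l_0))\le h^0(Y_J,V''\otimes\alpha(l_0))=O(d_k).
\]
By \eqref{eqint}, each decrease is at least $d_k$. So $h^1(W(l))=0$ for all $l\ge l_1$, with $l_1$ bounded. Larger multidegrees are reached by adding very general fibres one at a time and using the inductive hypothesis on each. This completes the induction.

\medskip
Step 4: mass. Take $Y_J=T$ in Step 3, and put $\mathcal G=\bigoplus_{l=l_1}^{l_1+N}\cO(l)$. The total dimension of $H^*(W\otimes\mathcal G)$ is at most $h^0(V\otimes\alpha\otimes\mathcal G)=O(d_k)$. The bundle $\mathcal G$ is a classical generator of $D^b(T)$ \cite[Theorem 4]{Orl}. So the structure sheaf of the diagonal is a summand of an iterated extension of shifts of $\mathcal G\boxtimes\mathcal G$. Hence $W$ is a summand of an iterated extension of a fixed number of shifts of $H^*(W\otimes\mathcal G)\otimes\mathcal G$. Subadditivity of mass gives $m(V')=m(W)=O(d_k)$, and then $m(V'')\le m(V)+m(V')=O(d_k)$.\qed

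\subsection{Proof of Proposition \ref{propcomp}}
Item (1) is part of Lemma \ref{lemtau}. All statements below are meant eventually, and $\cP=\cP_\tau$. By Proposition \ref{propvan}, objects of $\cP(>\frac12)$ lie in $D^{\le-1}$, and objects of $\cP(<-\frac12)$ lie in $D^{\ge1}$. Applying this to the extreme HN factors of a sheaf, we get
\begin{equation}\label{eqsheaf}
G\text{ is a sheaf}\ \Longrightarrow\ G\in\cP([-\tfrac12,\tfrac12]).
\end{equation}

If $G\in\cP((-\frac12,\frac12))$, then $G$ is a vector bundle by Proposition \ref{propvan}. Conversely let $G$ be a vector bundle, and let $G_\pm$ be its HN factors of phase $\pm\frac12$. They have rank zero by \eqref{eqtau}. We have $G_+\in D^{\le0}$, and the cone of $G_+\to G$ lies in $D^{\ge0}$. So $G_+$ is a subsheaf of $G$, and it is zero. The fibre of $G\to G_-$ lies in $D^{\le0}$, so $G_-\in D^{\le0}$. Since also $G_-^\vee\in D^{\le0}$, the object $G_-$ is a vector bundle, and it is zero.

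Next let $V\in\cP(\psi)$ be nonzero, with $|\psi|<\frac12$. It is a vector bundle of slope $\mu_\phi+\tan\pi\psi$. Suppose that $V'\subset V$ is a nonzero saturated subsheaf with $\mu(V')\ge\mu(V)$ which satisfies the hypothesis of Lemma \ref{lemformal}(3), and put $V''=V/V'$. We claim that
\begin{equation}\label{eqsub}
V',V''\in\cP(\psi).
\end{equation}
Both lie in $\cD_k$. They have mass $O(d_k)$ by Propositions \ref{propvan} and \ref{propbound}, so \eqref{eqsheaf} applies to them. The triangle $V''[-1]\to V'\to V$ gives $V'\in\cP([-\frac12,\psi])$. By \eqref{eqtau} the argument of $Z_\tau(V')$ is at least $\pi\psi$, so $V'\in\cP(\psi)$. Then $V''\in\cP([\psi,\frac12])$ and $Z_\tau(V'')\in\R e^{\ai\pi\psi}$, so $V''\in\cP(\psi)$.

The maximal destabilising subsheaf of $V$ satisfies the hypothesis of Lemma \ref{lemformal}(3), since $\GG$ preserves slopes and slope semistability. By \eqref{eqsub} it has the slope of $V$. So $V$ is slope semistable. As $\tan\pi\psi$ increases with $\psi$, the $\tau$-HN filtration of a vector bundle has slope semistable quotients of strictly decreasing slopes. This proves (2).

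For (3), the object $V=\Psi_k(G_0)$ lies in $\cP(0)$ by (1), so it is a slope semistable bundle. Let $V'\subset V$ be a direct sum of reflexive stable subsheaves of slope $\mu(V)$, of the largest possible rank. Its saturation has the same degree, so the two agree in codimension one. Both are reflexive, so $V'$ is saturated. By maximality, every morphism to $V$ from a reflexive stable sheaf of slope $\mu(V)$ has image in $V'$.

Lemma \ref{lemformal}(3) therefore gives a triangle $G'\to G_0\to G''$ with image $V'\to V\to V''$. By \eqref{eqsub} and (1), it is a short exact sequence in $\cP_{\rho_k}(\phi)$. It splits because $G_0$ is polystable, so $V=V'\oplus V''$. If $V''\ne0$, it contains a reflexive stable subsheaf of slope $\mu(V)$, contrary to maximality. Hence $V=V'$ is slope polystable.\qed

\section{Summary of the main results}\label{secmain}

\begin{thm}\label{thmss}
Let $\sigma$ be a large volume stability condition on $X\subset\PP^N$. Let $s_1<\dots<s_N$ be integers, let $\phi\in I=I(\sigma,s)$, and give $T$ the metric $\omega_{\sigma,\phi}$. For every $R$ there is $k_0$ such that the following hold for all $k\ge k_0$ and all nonzero $E\in D^b(X)$ with $m_\sigma(E)\le R$.
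\begin{enumerate}
\item $E$ is $\sigma$-semistable of phase $\phi$ if and only if $\cN_k(E)$ is a slope semistable vector bundle of slope $\mu_\phi$.
\item If $E\in\cP_\sigma(I)$, then $\cN_k(E)$ is a vector bundle, and
\begin{equation}\label{eqmain}
\deg\cN_k(E)-\mu_\phi\rk\cN_k(E)=d_k\im\big(e^{-\ai\pi\phi}Z_\sigma(E)\big).
\end{equation}
\item If $E\in\cP_\sigma(I)$, and $E_{>\phi}\to E$ is the part of its HN filtration with phases greater than $\phi$, then $\cN_k(E_{>\phi})$ is the part of the slope HN filtration of $\cN_k(E)$ with slopes greater than $\mu_\phi$.
\end{enumerate}
\end{thm}

\begin{proof}
The Chern characters of $\pi_k^*\iota_*E$ and $\pi_0^*\iota_*E$ are the same polynomial in $H$. So $\cN_k(E)$ has diagonal class, and its charge for $\Theta\sigma_Z$ is $d_kZ_\sigma(E)$. With \eqref{eqdeg} this gives \eqref{eqmain}.

The HN factors of objects of mass at most $R$ have finitely many classes. By Proposition \ref{proppull}(1), for large $k$ the functor $\cN_k$ takes the HN filtration of $E$ to the HN filtration of $\cN_k(E)$ for $\Theta\sigma_Z$, with the same phases. In particular $\cN_k(E)\in\cD_k(R)$.

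By Proposition \ref{propcomp}(1), we have $E\in\cP_\sigma(\phi)$ if and only if $\cN_k(E)\in\cP_\tau(0)$. Proposition \ref{propcomp}(2) and \eqref{eqtau} then give (1). Applying (1) to each of the finitely many phases in $I$ which occur gives (2). Finally, $\cN_k(E_{>\phi})$ is a vector bundle in $\cP_\tau(>0)$, and the quotient of $\cN_k(E)$ by it is a vector bundle in $\cP_\tau(\le0)$. So (3) follows from Proposition \ref{propcomp}(2).
\end{proof}

Together with Lemma \ref{lemc}, this proves statement (A) of the introduction.

\begin{rem}
The condition $\phi\in I(\sigma,s)$ is open in $(\sigma,\phi)$, and $\cN_k$ depends on neither $\sigma$ nor $\phi$. So when $E$ loses stability across a wall, the bundles $\cN_k(E)$ stay the same, and they are destabilised by the change of the K\"ahler class $[\omega_{\sigma,\phi}]$.
\end{rem}

\begin{rem}
For some $\sigma$ one K\"ahler metric serves for all phases. Let $s_j$ be the integers nearest to the roots of $\re(x-z)^N$, and define the invariant charge $Z$ by $p_\sigma=-S-\ai\im(x-z)^N$. It differs from $Z_z$ by $O(1/a)$, so it satisfies \eqref{eqlv} for large $a$. Here $I=(\frac12,\frac32)$, and the metrics $\omega_{\sigma,\phi}$ are all proportional to $\omega_{\sigma,1}$. With respect to that metric,
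\[
d_kZ_\sigma(E)=-\rk\cN_k(E)-\ai\deg\cN_k(E),
\]
and for large $k$ the functor $\cN_k$ takes the whole HN filtration of $E\in\cP_\sigma(I)$ to the slope HN filtration of $\cN_k(E)$.
\end{rem}

\section{Hermitian--Einstein metrics and Bridgeland polystability}\label{seche}

We keep $\sigma$, $s$, $\phi\in I$ and $\omega$ as in Theorem \ref{thmss}. The following is statement (B).

\begin{thm}\label{thmhe}
For every nonzero $E\in D^b(X)$ there is $k_0$ such that, for each $k\ge k_0$, the following are equivalent.
\begin{enumerate}
\item $E$ is $\sigma$-polystable of phase $\phi$.
\item $\cN_k(E)$ is a slope polystable vector bundle of slope $\mu_\phi$.
\item $\cN_k(E)$ is a vector bundle which has a Hermitian metric $h$ whose Chern curvature satisfies
\[
\frac{\ai}{2\pi}\Lambda_\omega F_h=\frac{\mu_\phi}{\mathrm{Vol}(T,\omega)}\,\mathrm{Id}.
\]
\end{enumerate}
\end{thm}

\begin{proof}
The equivalence of (2) and (3) is the Donaldson--Uhlenbeck--Yau theorem \cite{Kob,UY}. Propositions \ref{proppull}(2) and \ref{propcomp}(3) show that (1) implies (2).

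Assume (2). Then $E\in\cP_\sigma(\phi)$ by Theorem \ref{thmss}. Let $0\to E'\to E\to E''\to0$ be exact in $\cP_\sigma(\phi)$. Its image under $\cN_k$ is an exact sequence of semistable bundles of the same slope, which splits since the middle term is polystable. By Proposition \ref{proppull}(3) the original sequence splits. So $E$ is polystable.
\end{proof}

We end with the variational form of the correspondence. For a $\Z$-indexed filtration of a bundle $V$ by saturated subsheaves $V_{\le q}$, the non-Archimedean Donaldson functional of \cite{HK} is
\[
\mathcal M^{\mathrm{NA}}(V_{\le\bullet})=2\sum_q\rk(V_{\le q})\big(\mu(V)-\mu(V_{\le q})\big).
\]
For an integral K\"ahler class, it is shown in \cite{HK} to be the asymptotic slope of Donaldson's functional along the associated rays of Fubini--Study metrics.

\begin{cor}\label{cordon}
Let $0\ne E\in\cP_\sigma(I)$ with $Z_\sigma(E)\in\R e^{\ai\pi\phi}$. The following hold for all large $k$.
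\begin{enumerate}
\item Donaldson's functional of $\cN_k(E)$ is bounded below if and only if $E$ is $\sigma$-semistable. It attains its infimum if and only if $E$ is $\sigma$-polystable.
\item If $E$ is $\sigma$-semistable, then $\cN_k(E)$ has a filtration by subbundles whose quotients are Hermitian--Einstein of slope $\mu_\phi$.
\item Fix a finite $\Z$-indexed filtration $E_{\le\bullet}$ of $E$ whose factors lie in $\cP_\sigma(I)$. For $k$ large in terms of this filtration, $\cN_k(E_{\le\bullet})$ is a filtration by subbundles, and
\[
\mathcal M^{\mathrm{NA}}\big(\cN_k(E_{\le\bullet})\big)=-2d_k\sum_q\im\big(e^{-\ai\pi\phi}Z_\sigma(E_{\le q})\big).
\]
\end{enumerate}
\end{cor}

\begin{proof}
The bundle $\cN_k(E)$ has slope $\mu_\phi$ by \eqref{eqmain}. Donaldson's functional is bounded below exactly for semistable bundles \cite{Jac}, and its minimisers are the Hermitian--Einstein metrics \cite{Kob}. So (1) follows from Theorems \ref{thmss} and \ref{thmhe}. For (2), apply Theorem \ref{thmhe} to the Jordan--H\"older factors of $E$. For (3), apply Theorem \ref{thmss}(2) to the factors and to each $E_{\le q}$.
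\end{proof}

\begin{thebibliography}{BLMNPS}

\bibitem[BLMNPS]{BLMNPS} A.~Bayer, M.~Lahoz, E.~Macr\`i, H.~Nuer, A.~Perry and P.~Stellari, \emph{Stability conditions in families}, Publ. Math. IH\'ES \textbf{133} (2021), 157--325.

\bibitem[BM]{BM} A.~Bayer and E.~Macr\`i, \emph{Projectivity and birational geometry of Bridgeland moduli spaces}, J. Amer. Math. Soc. \textbf{27} (2014), 707--752.

\bibitem[Br]{Br} T.~Bridgeland, \emph{Stability conditions on triangulated categories}, Ann. of Math. \textbf{166} (2007), 317--345.

\bibitem[CZ]{CZ} T.~C.~Collins and Y.~Zhang, \emph{The deformed vortex equations and equivariant stability conditions}, arXiv:2607.17459.

\bibitem[DMS]{DMS} R.~Dervan, J.~B.~McCarthy and L.~M.~Sektnan, \emph{$Z$-critical connections and Bridgeland stability conditions}, arXiv:2012.10426.

\bibitem[Don]{Don} S.~K.~Donaldson, \emph{Infinite determinants, stable bundles and curvature}, Duke Math. J. \textbf{54} (1987), 231--247.

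\bibitem[Dou]{Dou} M.~R.~Douglas, \emph{Dirichlet branes, homological mirror symmetry, and stability}, Proc. ICM Beijing 2002, Vol.~III, 395--408.

\bibitem[FLZ]{FLZ} L.~Fu, C.~Li and X.~Zhao, \emph{Stability manifolds of varieties with finite Albanese morphisms}, Trans. Amer. Math. Soc. \textbf{375} (2022), 5669--5690.

\bibitem[HKKP]{HKKP} F.~Haiden, L.~Katzarkov, M.~Kontsevich and P.~Pandit, \emph{Towards categorical K\"ahler geometry}, arXiv:2609.00978.

\bibitem[HK]{HK} Y.~Hashimoto and J.~Keller, \emph{Quot-scheme limit of Fubini--Study metrics and Donaldson's functional for vector bundles}, \'Epijournal G\'eom. Alg\'ebrique \textbf{5} (2021), Art.~21.

\bibitem[Ike]{Ike} A.~Ikeda, \emph{Mass growth of objects and categorical entropy}, Nagoya Math. J. \textbf{244} (2021), 136--157.

\bibitem[Jac]{Jac} A.~Jacob, \emph{Existence of approximate Hermitian--Einstein structures on semi-stable bundles}, Asian J. Math. \textbf{18} (2014), 859--883.

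\bibitem[Kob]{Kob} S.~Kobayashi, \emph{Differential geometry of complex vector bundles}, Princeton University Press, 1987.

\bibitem[KSY]{KSY} J.~Kryczka, A.~Sheshmani and S.-T.~Yau, \emph{A Donaldson--Uhlenbeck--Yau correspondence for objects of the derived category}, arXiv:2612.39564.

\bibitem[Li1]{Lireal} C.~Li, \emph{A real reduction of stability conditions}, preprint, 2025.

\bibitem[Li2]{Li} C.~Li, \emph{A remark on stability conditions on smooth projective varieties}, arXiv:2601.22994.

\bibitem[LLL+]{LLL} C.~Li, Zh.~Liu, Zi.~Liu, E.~Macr\`i, A.~Perry, P.~Stellari and X.~Zhao, \emph{Stability conditions and moduli spaces on projective families}, arXiv:2607.28411.

\bibitem[LMPSZ]{LMPSZ} C.~Li, E.~Macr\`i, A.~Perry, P.~Stellari and X.~Zhao, \emph{Stability conditions on products of curves and Hilbert schemes of surfaces}, arXiv:2512.14207.

\bibitem[Liu]{Liu} Y.~Liu, \emph{Stability conditions on product varieties}, J. Reine Angew. Math. \textbf{770} (2021), 135--157.

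\bibitem[MYY]{MYY} H.~Minamide, S.~Yanagida and K.~Yoshioka, \emph{Some moduli spaces of Bridgeland's stability conditions}, arXiv:1111.6187.

\bibitem[MY]{MY} Y.~Mizuno and T.~Yoshida, \emph{Projectivity of Bridgeland moduli spaces}, arXiv:2612.36353.

\bibitem[Muk]{Muk} S.~Mukai, \emph{Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves}, Nagoya Math. J. \textbf{81} (1981), 153--175.

\bibitem[Mum]{Mum} D.~Mumford, \emph{Lectures on curves on an algebraic surface}, Ann. of Math. Studies 59, Princeton University Press, 1966.

\bibitem[Orl]{Orl} D.~Orlov, \emph{Remarks on generators and dimensions of triangulated categories}, Mosc. Math. J. \textbf{9} (2009).

\bibitem[Pol]{Pol} A.~Polishchuk, \emph{Constant families of $t$-structures on derived categories of coherent sheaves}, Mosc. Math. J. \textbf{7} (2007), 109--134.

\bibitem[UY]{UY} K.~Uhlenbeck and S.-T.~Yau, \emph{On the existence of Hermitian--Yang--Mills connections in stable vector bundles}, Comm. Pure Appl. Math. \textbf{39} (1986), S257--S293.

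\bibitem[Wan]{Wang} X.~Wang, \emph{Balance point and stability of vector bundles over a projective manifold}, Math. Res. Lett. \textbf{9} (2002), 393--411.

\end{thebibliography}

\end{document}
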